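\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propn}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\util}{\tilde u}
\newcommand{\vtil}{\tilde v}

\begin{document}

\title[Disk-like global sections for arbitrary Reeb flows]{Disk-like global surfaces of section for arbitrary Reeb flows in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A periodic orbit of a Reeb flow on a closed connected $3$-manifold bounds a disk-like global surface of section exactly when it is unknotted and all other periodic orbits link it positively. We prove this with no hypothesis on the contact structure, the self-linking number, the Conley-Zehnder indices or the degeneracy of the flow. The disk is smooth in its interior. It can be taken smooth up to the boundary unless the return map of the orbit is infinitely tangent to the identity, and an example shows that this exception is needed.
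\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to decide which periodic orbits of a three-dimensional Reeb flow bound disk-like global surfaces of section, when nothing is assumed about the contact form.

Let $\lambda$ be a smooth contact form on a closed connected $3$-manifold $M$, oriented by $\lambda\wedge d\lambda$. We write $\xi=\ker\lambda$, and $R$ for the Reeb vector field. Periodic orbits are taken to be prime and are oriented by the flow. A \emph{spanning disk} for a periodic orbit $P$ is a smoothly embedded oriented disk with oriented boundary $P$, and $P$ is \emph{unknotted} if it has one. Another orbit \emph{links $P$ positively} if its intersection number with every spanning disk is positive. On a rational homology sphere this just says that the linking number is positive.

\begin{defn}
A \emph{disk-like global surface of section} is a topologically embedded closed disk $\Sigma$ whose boundary is a periodic orbit $P$, such that $\Sigma\setminus P$ is a smooth surface transverse to $R$ which every trajectory in $M\setminus P$ meets infinitely often in both time directions. It is \emph{smooth} if it is smoothly embedded up to the boundary. An \emph{adapted open book} with binding $P$ is a smooth fibration $M\setminus P\to\R/\Z$, equal to the angular coordinate in a topological tubular neighborhood of $P$, whose fibers have disk-like global surfaces of section as their closures.
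\end{defn}

Hofer, Wysocki and Zehnder~\cite{convex} found such a section for every dynamically convex contact form on $S^3$, that is, when the Conley-Zehnder index $\mu_{CZ}$ of each periodic orbit is at least $3$. The possible boundaries were identified in~\cite{Hr}, in terms of the self-linking number $sl$.

\begin{theorem}[Hryniewicz]\label{thm_Hr}
For a dynamically convex contact form on $S^3$, the periodic orbits that bound disk-like global surfaces of section are the unknotted ones with $sl=-1$. Each of them binds an adapted open book.
\end{theorem}

Hryniewicz and Salom\~ao~\cite{HS3} recently showed, still for dynamically convex forms, that any two periodic orbits link positively and that every finite nonempty set of orbits bounds a global surface of section of some genus. In particular, the condition on $sl$ is redundant in Theorem~\ref{thm_Hr}. Without dynamical convexity the best available statement about disks is the following one, from~\cite[Theorem~1.7]{HS2}; see also~\cite{HS1,HSW}.

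\begin{theorem}[Hryniewicz and Salom\~ao]\label{thm_HS}
Let $P$ be an unknotted periodic orbit of a tight contact form on $S^3$, with $sl(P)=-1$ and $\mu_{CZ}(P)\geq3$. If $P$ has nonzero linking number with all periodic orbits of index at most $2$, then $P$ binds an adapted open book.
\end{theorem}

These conditions are necessary for non-degenerate forms~\cite{HS1}, and the degenerate case is left open in~\cite{HS2}. The criterion of~\cite{HSW} for sections of genus zero also assumes a positive index along the boundary, as well as a supporting open book. The criterion of~\cite{SFS} for general flows assumes a positive rotation number and positive linking with all invariant measures. The necessity of these two criteria is established under a genericity assumption.

To describe what happens in general we need one local notion. Let $\rho$ be the transverse rotation number of an unknotted orbit $P$, counted in full turns in the framing given by a spanning disk. If $M=S^3$ and $sl(P)=-1$, then $\mu_{CZ}(P)\geq3$ is equivalent to $\rho>0$. Let $f$ be the germ of the return map of $P$, written in a Darboux coordinate $z=x+iy$ on a transverse disk. If $\rho=0$ then the eigenvalues of $Df(0)$ are positive, so there is a unique germ $g$ with
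\begin{equation}\label{genfun}
f(z)-z=-i\nabla g\Big(\frac{z+f(z)}{2}\Big),\qquad g(0)=0 .
\end{equation}

\begin{defn}
The orbit $P$ is \emph{twisting} if $\rho>0$, or if $\rho=0$ and, in some Darboux coordinate, the origin is an isolated critical point and a local maximum of $g$.
\end{defn}

The second alternative is close to the symplectically degenerate maxima of Hingston and Ginzburg, see~\cite{Gin}. Our main result says that the evident topological obstruction is the only one.

\begin{theorem}\label{main}
Let $P$ be a periodic orbit of any contact form on any closed connected $3$-manifold $M$. The following are equivalent.
\begin{itemize}
\item[(i)] $P$ bounds a disk-like global surface of section.
\item[(ii)] $P$ binds an adapted open book.
\item[(iii)] $P$ is unknotted and every other periodic orbit links $P$ positively.
\end{itemize}
When they hold, $(M,\xi)$ is the tight $3$-sphere, $sl(P)=-1$ and $P$ is twisting.
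\end{theorem}

So tightness, the self-linking number and the local behavior of the flow all become conclusions. The theorem is also a characterization of the tight $3$-sphere in the spirit of~\cite{EH,char1}, in which no index appears. If the contact topology is known beforehand, only orbits of low index have to be tested. The next statement contains Theorems~\ref{thm_Hr} and~\ref{thm_HS}, and makes the latter an equivalence.

\begin{theorem}\label{main_index}
A periodic orbit $P$ of a tight contact form on $S^3$ bounds a disk-like global surface of section if and only if it is unknotted and twisting, $sl(P)=-1$, and $P$ has nonzero linking number with all other periodic orbits of index at most $2$.
\end{theorem}

The last result concerns regularity along the boundary.

\begin{theorem}\label{main_reg}
Under the conditions of Theorem~\ref{main}, $P$ bounds a smooth disk-like global surface of section, except possibly when $\rho=0$ and $f-\mathrm{id}$ vanishes to infinite order at the origin. On the other hand, there is a smooth tight contact form on $S^3$ with an orbit that satisfies these conditions but bounds no $C^1$-embedded disk-like global surface of section.
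\end{theorem}

The exception never occurs for a real-analytic form, since $f$ would be the identity and the nearby orbits would not link $P$. We make no claim about sections of higher genus.

\medskip
\noindent{\bf Outline of the proofs.} Assume (iii). In Section~\ref{sec_local} we alter $\lambda$ near $P$ so that the only short orbits not linking $P$ positively are finitely many parallel copies of $P$. In Section~\ref{sec_curves}, Hofer's filling by disks~\cite{Ho}, applied to a surgery and to a branched cover, shows that $\rho\geq0$ and that $P$ is the standard transverse unknot. Hence $P$ can be shrunk to a tiny orbit of another form, whose short orbits do not link it. The linking filtration on embedded contact homology, an idea of Hutchings~\cite{Hu2}, then gives curves through generic points with all ends on the copies of $P$. An index count shows that $P$ is twisting, and the curves converge to transverse planes. In Section~\ref{sec_sections} we average these planes along the flow, as in the theory of Schwartzman, Fried and Sullivan (see~\cite{SFS}). For $\rho=0$ this needs the fact that a trajectory converging to $P$ turns around it infinitely often, however flat $g$ is. That is proved in the appendix.

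\section{Preliminaries}

From now on $P$ is an unknotted orbit of period $T$, and $W=M\setminus P$. Intersection with a spanning disk $D$ defines a class $\ell\in H^1(W;\Z)$. The framing of $P$ given by $D$, called the Seifert framing, does not depend on $D$. A \emph{longitude} is a push-off of $P$ in this framing. It is contractible in $W$.

We often use the standard fact that a contact form $\alpha$ is a $C^\infty$-limit of non-degenerate forms $h\alpha$ which keep finitely many prescribed periodic orbits.

\subsection{Pseudo-holomorphic curves}

A \emph{curve} is a connected finite-energy holomorphic curve $\util=(a,u)$ in $\R\times M$, for one of the usual $\R$-invariant almost complex structures $J$ attached to a contact form $\alpha$. Its \emph{area} is $\int u^*d\alpha$.

Let $\gamma$ be an orbit of a non-degenerate form, with rotation number $\rho_\gamma$ in some framing, and suppose $|m\rho_\gamma|<1$. In that framing $\mu_{CZ}(\gamma^m)=\operatorname{sign}\rho_\gamma\in\{-1,0,1\}$. By~\cite{props2}, an end at $\gamma^m$ which is not contained in $\R\times\gamma$ satisfies
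\begin{equation}\label{wind}
\mathrm{wind}\leq0\ \text{ if the end is positive},\qquad \mathrm{wind}\geq0\ \text{ if it is negative}.
\end{equation}
If $P$ is an orbit of $\alpha$ and $\util$ does not map into $\R\times P$, positivity of intersections gives
\begin{equation}\label{count}
0\leq\util\cdot(\R\times P)=\sum_{\text{positive ends}}\ell(c)-\sum_{\text{negative ends}}\ell(c),
\end{equation}
where $c$ is the image under $u$ of a circle far out on the end, oriented by the flow. This also holds in a cobordism in which $\R\times P$ is holomorphic.

\begin{theorem}[Siefring {\cite[Theorem~2.6]{Si}}]\label{thm_Si}
Let $\alpha$ be non-degenerate and let $\util$ be a somewhere injective curve other than a trivial cylinder. Suppose that $u$ misses its asymptotic orbits, and that ends at covers of the same orbit have the same ratio of winding to multiplicity. Then $u$ is an embedding transverse to the Reeb vector field, and at each end the winding is coprime to the multiplicity.
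\end{theorem}

We need Hofer's existence theorems together with the energy bounds and the families of disks that their proofs provide.

\begin{theorem}[Hofer~\cite{Ho}, see also~\cite{AH}]\label{thm_Ho}
Let $(Y,\zeta)$ be a closed contact $3$-manifold.
\begin{itemize}
\item[(a)] Arbitrarily near a given overtwisted disk there is a disk $S$, depending only on the germ of $\zeta$ there, with the following property. For each form $\alpha$ defining $\zeta$ and a suitable $J$, there is a nonconstant plane of energy at most $1+\int_S|d\alpha|$. It bubbles off from a path of holomorphic disks which starts at a constant and whose boundaries stay as close as we wish to $\{0\}\times S$.
\item[(b)] If $\pi_2(Y)\neq0$, there is a compact surface $S$ such that each form $\alpha$ defining $\zeta$ has a contractible closed trajectory of period at most $1+\int_S|d\alpha|$.
\end{itemize}
\end{theorem}

\subsection{Embedded contact homology}

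For a non-degenerate $\alpha$ defining $\xi$ and $\Gamma\in H_1(M)$, the group $ECH(M,\xi,\Gamma)$ is the homology over $\Z/2$ of a complex generated by certain finite sets of periodic orbits with multiplicities, of total class $\Gamma$. The action of a generator is its total period. We use three facts; see~\cite{Hu1} for background.
\begin{itemize}
\item[(E1)] For generic $J$ and $x$ in a dense subset of $M$, the map $U$ on $ECH$ is induced by a chain map that counts unions of trivial cylinders with one embedded curve of Fredholm index $2$ through $(0,x)$ \cite[Section~3]{Hu1}.
\item[(E2)] There are $\Gamma$, with $c_1(\xi)+2\,\mathrm{PD}(\Gamma)$ torsion, and $\sigma\in ECH(M,\xi,\Gamma)$ with $U\sigma\neq0$. This rests on work of Taubes and of Kronheimer and Mrowka, see~\cite[Section~2]{CH}.
\item[(E3)] Let $\alpha_+=h\alpha$ with $h>1$, both forms being non-degenerate. Take any compatible almost complex structure on the completed cobordism between them which is cylindrical and generic on the ends. Then a class represented for $\alpha_+$ by a cycle of action less than $A$ is represented for $\alpha$ by a cycle of action less than $A$, each generator of which is the negative end of a broken holomorphic curve starting at a generator of the first cycle. See \cite[Theorem~1.9]{HT} and \cite[Section~2]{CH}.
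\end{itemize}

\subsection{Transverse unknots}\label{ssec_unknots}

Put $\beta=\frac12(x\,dy-y\,dx)$. A transverse knot is \emph{standard} if it is transversely isotopic to a small circle $\{s=0,\ |z|=r\}$ in a chart where $\xi=\ker(ds+\beta)$. Any two standard knots differ by a contactomorphism of $M$.

If $\xi$ is tight, then $c_1(\xi)$ vanishes on $\pi_2$, an unknot with $sl=-1$ is standard, and every other transverse unknot is an iterated stabilization of a standard one \cite{El1,El2}. If $\xi$ is overtwisted, the complement of any transverse unknot contains an overtwisted disk \cite[Corollary~2.3]{Et}. The double cover of the tight $3$-sphere branched along a stabilized knot is overtwisted~\cite{Pl}.

\section{The flow near the orbit}\label{sec_local}

\subsection{A normal form}

Let $B\subset\C$ be a small disk about $0$. On $N=\R/\Z\times B$, with coordinates $(t,z)$, the form $H\,dt+\beta$ is a positive contact form when $H-\frac12z\cdot\nabla H>0$. Gradients are always taken in $z$. Parametrized by $t$, the Reeb trajectories solve
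\begin{equation}\label{ode}
\dot z=-i\nabla H(t,z).
\end{equation}

\begin{lemma}\label{normal}
There are tubular coordinates $N$ about $P=\{z=0\}$, in the Seifert framing, in which $\lambda=H\,dt+\beta$ and the following holds.
\begin{itemize}
\item[(a)] If $\rho\neq0$ then $H=T-Q_t(z)+O(|z|^3)$, where the quadratic forms $Q_t$ are definite with the sign of $\rho$.
\item[(b)] If $\rho=0$ and $\epsilon>0$ is given, then
\begin{equation}\label{cone}
|\nabla H-\nabla g|\leq\epsilon|\nabla g|,\qquad|H-T-g|\leq\epsilon|z||\nabla g| .
\end{equation}
If $P$ is hyperbolic, $g$ here denotes a nonzero multiple of $xy$. Otherwise $g$ is the function in~\eqref{genfun} after a linear change of the given Darboux coordinate, $\|D^2g\|\leq\epsilon$ on $B$, and $f$ is the time-one map of~\eqref{ode}.
\end{itemize}
\end{lemma}

Normal forms as in (a) are known; compare~\cite{LS}.

\begin{proof}
After sliding a transverse disk along the flow, $\lambda$ restricts to $\beta$ on it. The return time $\tau$ then satisfies $d\tau=f^*\beta-\beta$ and $\tau(0)=T$. So $f$ and $T$ determine the germ of $\lambda$ along $P$. It is therefore enough to find a periodic Hamiltonian $H-T=O(|z|^2)$ of the stated kind with time-one map $f$ and rotation number $\rho$. Equality of the rotation numbers makes the framings agree.

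For (a), say $\rho>0$. In the universal cover of $SL(2,\R)$ consider the endpoints of the flows $\dot z=i\nabla Q_t(z)$ with $Q_t$ periodic and positive definite. The endpoint map is a submersion. So this set is open, and allowing $Q_t$ to jump does not enlarge it. It is thus a conjugation-invariant semigroup containing all rotations by positive angles. Among elements of positive rotation number it contains the elliptic and central ones, and by openness the parabolic ones. It contains the hyperbolic ones because $-\mathrm{diag}(c,c^{-1})$ is a product of two conjugates of a quarter turn. This produces $Q_t$. The remaining factor $Df(0)^{-1}\circ f$ is generated by a Hamiltonian of order $|z|^3$ supported in $0<t<1$.

The hyperbolic case of (b) is obtained in the same way from the flow of a multiple of $xy$, shrinking $B$. In the other case $Df(0)$ is unipotent. Equation~\eqref{genfun} is equivariant under linear symplectic maps, so we can make $\|D^2g\|$ as small as we like on a small disk. For $|s|\leq1$ let $f_s$ be the map given by~\eqref{genfun} with $sg$ in place of $g$. Differentiation shows that this isotopy has the Hamiltonian $K_s=g\circ(\mathrm{id}-\frac s2i\nabla g)^{-1}$. Fix $\nu:[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$. The isotopy $f_{t-\nu(t)}\circ f_{\nu(t)}$ ends at $f$ and has the Hamiltonian
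\[
(1-\nu')K_{t-\nu}+\nu'K_\nu\circ f_{t-\nu}^{-1}.
\]
This is smooth and periodic, being $K_t$ near $t=0$ and $K_{t-1}$ near $t=1$. It is an affine combination, with bounded coefficients, of functions $g\circ\Phi$ where $|\Phi(z)-z|\leq C|\nabla g(z)|$ and $\|D\Phi-I\|\leq C\sup\|D^2g\|$. The estimates~\eqref{cone} follow. The rotation number is a small integer, hence zero.
\end{proof}

We take $B$ so small that $H-\frac12z\cdot\nabla H$ is close to $T$. If $\rho=0$ and (iii) holds, then $0$ is the only critical point of $g$ in $B$: by~\eqref{cone} any other one gives an orbit $\{z=\mathrm{const}\}$ with $\ell=0$.

\subsection{Modifying the contact form}

A \emph{modification of size $\delta$} is a form $\lambda'$ obtained by replacing $H$ with a function $H'$ such that $H'=H$ for $|z|\geq\delta$, $\|H'-H\|_{C^1}\leq\delta$, and $H'=\mathrm{const}-a|z|^2$ near $z=0$ for some $a\neq0$. It has two properties.
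\begin{itemize}
\item[(M1)] For small $\delta$, the equation $H'(t,\sqrt h\,z)=hH(t,z)$ defines a function $h$ that is $C^1$-close to $1$. The diffeomorphism $(t,z)\mapsto(t,\sqrt h\,z)$ pulls $\lambda'$ back to $h\lambda$. So we may view $\lambda'$ as a form defining $\xi$.
\item[(M2)] Given $A$ and a neighborhood of $P$, if $\delta$ is small then every orbit of $\lambda'$ of period at most $A$ which meets $\{|z|\leq\delta\}$ stays in that neighborhood. Indeed, the Reeb vector fields converge uniformly to $R$ as $\delta\to0$.
\end{itemize}
Neither property uses the shape of $H'$ near $z=0$.

\begin{defn}
Let $A\geq2T$ and let $\alpha$ be a contact form having $P$ as an orbit. An \emph{$A$-cluster} for $\alpha$ is a finite set of periodic orbits $P_0=P,P_1,\dots,P_k$ such that:
\begin{itemize}
\item[(C1)] $P_j$ is the graph in $N$ of a loop $z_j(t)$, and $z_i-z_j$ has winding number zero for $i\neq j$;
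\item[(C2)] the period of $P_j$ lies in $(\frac34T,\frac54T)$, and its rotation number in the framing of $N$ satisfies $|\rho_j|<T/(2A)$;
\item[(C3)] every other periodic orbit of period at most $A$ has $\ell>0$.
\end{itemize}
\end{defn}

By (C2), the bounds~\eqref{wind} apply to all covers of the $P_j$ of period at most $A$. If all covers of the $P_j$ are non-degenerate, they remain an $A$-cluster for $C^\infty$-close forms that keep them as orbits.

Fix a smooth even function $m$ with $m(u)=|u|/2$ for $|u|\geq1$ and $m''>0$ on $(-1,1)$, and put
\[
\max\nolimits_\tau(u,v)=\tfrac12(u+v)+\tau\,m\big((u-v)/\tau\big).
\]
This equals $\max(u,v)$ where $|u-v|\geq\tau$, and its differential is a convex combination of $du$ and $dv$. Define $\min_\tau$ similarly.

\begin{lemma}\label{model}
Let $A\geq2T$. Suppose that $\rho>0$, or that $\rho=0$, $\epsilon\leq T/(100A)$ and $0$ is the only critical point of $g$ in $B$. Then there are modifications $\lambda'$ of arbitrarily small size with finitely many orbits $P_j=\{z=z_j\}$, $z_0=0$, which are non-degenerate with all their covers, satisfy {\rm(C1)} and {\rm(C2)}, and have these properties.
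\begin{itemize}
\item[(a)] Every other orbit of period at most $A$ has $\ell>0$ or misses the support of $\lambda'-\lambda$.
\item[(b)] If $\rho>0$, or if $g$ has a local maximum at $0$, then $P_0$ is the only $P_j$ and $\rho_0>0$. Otherwise $\rho_j\leq0$ for all $j$.
\end{itemize}
In particular, under {\rm(iii)} the $P_j$ form an $A$-cluster.
\end{lemma}

\begin{proof}
In each case below the nonzero $\rho_j$ are proportional to a small parameter $a>0$, which we choose so as to make them irrational.

If $\rho>0$, take $a$ with $a|z|^2\leq\frac12Q_t(z)$, then $c>0$ small, and put $H'=\min_{c/2}(H,\,T-c-a|z|^2)$. On a punctured tube independent of $c$ we have $z\cdot\nabla H'<0$, so $\arg z$ increases along trajectories. Now use (M2).

Let $\rho=0$. First replace $H$ by $T+g+\chi(|z|/r)(H-T-g)$, where $r$ is small, $0\leq\chi\leq1$, $\chi=0$ on $[0,\frac12]$, $\chi=1$ on $[1,\infty)$ and $|\chi'|\leq3$. The first inequality in~\eqref{cone} still holds with $4\epsilon$. No Hamiltonian satisfying it has a nonconstant closed solution in $B$ of duration at most $4A/T$. In the hyperbolic case this is because $x^2-y^2$ is strictly monotone. In the other case $|\frac{d}{dt}\nabla g(z(t))|\leq2\epsilon|\nabla g(z(t))|$, so $\dot z$ stays in an open half-plane for that long.

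The Hamiltonian is now $T+g$ for $|z|\leq r/2$, and we shall replace $g$ by a function $g'$ on a much smaller disk. By (M2), applied to both steps, it suffices to examine the critical points of $g'$, which give the $P_j$, and its closed level curves.

\smallskip
\noindent\emph{Case 1: $0$ is a local maximum of $g$.} For small $c$ the component $\Delta$ of $\{g\geq-c\}$ containing $0$ is a disk. Choose $g_1$ on $\Delta$, equal to $g$ near $\partial\Delta$ and to $\mathrm{const}-|z|^2$ near $0$, with no critical point except $0$. Put $g'=\Phi\circ g_1$, where $\Phi(s)=s$ near $-c$, $0<\Phi'\leq1$, and $\Phi'=a$ outside the range of values taken on a collar where $g_1=g$. Then $|\nabla g'|$ is small, and all level curves are run through counterclockwise around $0$.

\smallskip
\noindent\emph{Case 2: $0$ is not a local maximum.} By Sard's theorem there is a small circle about $0$ transverse to $\{g=0\}$. Let $\chi_1$ be a radial cut-off which drops from $1$ to $0$ across a thin annulus about this circle. For small $\eta>0$, the differentials $dg$ and $d|z|$ are independent at the points of the annulus where $|g|\leq3\eta$. Choose a round disk $\Delta$ about $0$ such that $|g|<\eta$ and $\chi_1=1$ on $2\Delta$.

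We claim that there is a Morse function $g_1$ without local maxima, equal to $g$ outside $\Delta$ and to $\mathrm{const}+|z|^2$ near $0$, with $|g_1|<\eta$ on $\Delta$. Pick $p$ near $0$ with $g(p)>0$. Let $v$ be a smooth decreasing function of $|z-p|$, critical only at $p$, such that $0<v(0)<v(p)<g(p)$ and $-\eta<v<g$ on the circle $|z-p|=2|p|$. Inside this circle replace $g$ by $\max_\tau(g,v)$. For small $\tau$ the critical points lie in $\{|g-v|<\tau\}$, where $|\nabla g|$ and $|\nabla v|$ are bounded below. At such a point $b\nabla g+(1-b)\nabla v=0$ with $b=\frac12+m'$. So $b$ stays away from $0$ and $1$, and both $m''$ and $|\nabla(g-v)|$ are bounded below. The Laplacian there is
\[
\tau^{-1}m''\,|\nabla(g-v)|^2+O(1)>0 .
\]
Hence a $C^2$-small Morse perturbation has no local maximum. The origin is now a regular point, and we create there a minimum together with a saddle. This proves the claim.

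Take an odd function $\Psi$ with $|\Psi'|\leq1$, equal to the identity on $[-\eta,\eta]$ and supported in $[-3\eta,3\eta]$. Put $g'=g_1-(1-a)\chi_1\Psi(g_1)$. In
\[
dg'=\big(1-(1-a)\chi_1\Psi'(g_1)\big)\,dg_1-(1-a)\Psi(g_1)\,d\chi_1
\]
the first coefficient lies in $[a,2]$. So $g'$ has the same critical points as $g_1$, and $g'=ag_1$ on $2\Delta$. Taking $\eta$ and then $a$ small makes $|\nabla g'|$ small. Saddles have $\rho_j=0$, and minima have $\rho_j<0$ of order $a$.

As $a\to0$, the periods of the closed level curves that meet $\Delta$ tend uniformly to infinity. Any other closed level curve encloses a critical point, so it surrounds $\Delta$. If $0$ is not a local minimum of $g$, then $g$ has no local extremum and therefore takes both signs on every such curve. Since $g'$ has the sign of $g$ outside $\Delta$, these level curves do not exist. If $0$ is a local minimum, we may assume $g>3\eta$ on the annulus. The curves are then level curves of $g$, run through at most twice as fast, and their Reeb periods exceed $A$.
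\end{proof}

\subsection{An angular coordinate}

\begin{lemma}\label{angle}
Let $P$ be twisting. Then a neighborhood of $P$ has a homeomorphism onto $\R/\Z\times\D$, which is a diffeomorphism off $P$, whose angular coordinate $\theta\in\R/\Z$ represents $\ell$, satisfies $d\theta(R)>0$, and has infinite variation on every trajectory that converges to $P$ in forward or backward time. Unless $\rho=0$ and $f-\mathrm{id}$ is flat at $0$, the closure of some level set of $\theta$ is a smooth strip.
\end{lemma}

\begin{proof}
If $\rho>0$, take $\theta=\arg z/2\pi$ in Lemma~\ref{normal}. Then $d\theta(R)$ is bounded below by a positive constant.

If $\rho=0$, take $\epsilon\leq1/100$ and put $G=-g\geq0$. Let $V$ be a vector field on $B\setminus0$ with $|V-\nabla G|\leq|\nabla G|/100$. Its integral curves run from $0$ to the boundary of a small disk $\{G\leq c_0\}$. Let $\theta$ be constant on these curves and parametrize that boundary counterclockwise. Then $(t,G,\theta)$ are the required polar coordinates, and $d\theta(R)>0$ by~\eqref{cone}. The assertion about the variation is Proposition~\ref{spiral}.

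Suppose that $G$ is not flat, and let $G_k\geq0$ be its first nonzero Taylor term. At a maximum $e$ of $G_k$ on the unit circle, $\nabla G_k(e)$ is a positive multiple of $e$. So $\nabla G$ is almost radial near $0$ in a thin sector about $e$, and $V$ can be chosen tangent to the ray through $e$. That ray gives the smooth strip.
\end{proof}

Gradient lines of a generating function are used in a similar way, as a transverse foliation, by Yan~\cite{Ya}.

\section{From positive linking to transverse planes}\label{sec_curves}

Condition (iii) of Theorem~\ref{main} is assumed throughout this section.

\subsection{Curves with ends on a cluster}

\begin{lemma}\label{nice}
Let $\alpha$ be a non-degenerate form with an $A$-cluster. Let $\util$ be a somewhere injective curve, not a trivial cylinder, whose ends are at covers of the $P_j$ of period at most $A$. Then $u$ is an embedding transverse to the Reeb vector field, it misses every $P_j$, and its ends are simply covered with winding zero.
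\end{lemma}

\begin{proof}
Apply~\eqref{count} to $P_j$, using a spanning disk obtained from $D$ by an isotopy supported in $N$. By (C1), ends at the other $P_i$ contribute zero. Ends at $P_j$ contribute their windings. By~\eqref{wind} the right-hand side is a sum of nonpositive terms, so all these windings vanish and $u$ misses $P_j$. Theorem~\ref{thm_Si} gives the rest.
\end{proof}

\subsection{The rotation number and the transverse knot type}

\begin{lemma}\label{nonneg}
$\rho\geq0$.
\end{lemma}

\begin{proof}
Suppose $\rho<0$. With $b=|z|^2/2$ and $\varphi=\arg z$ we have $\lambda=H\,dt+b\,d\varphi$. For small $b>0$ the first derivatives of $H$ in $(t,b,\varphi)$ are bounded, and $\partial_bH\geq2a$ for some $a>0$. For small $c>0$ put $H_c=\max_{c/2}(H,\,T+c+ab)$. This equals $H$ for $b\geq2c/a$ and $T+c+ab$ near $b=0$. Extend it by the latter formula to negative $b$ until it vanishes, and collapse the $t$-circles there.

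The result is the $0$-surgery $M_0\cong M\#(S^1\times S^2)$, to which $\ell$ extends. The form $\lambda_c=H_c\,dt+b\,d\varphi$ is smooth on $M_0$, with $H_c$ and $t$ as area and angle coordinates about the new core. It is a contact form because $H_c-b\,\partial_bH_c\geq T/2$. If we use $\arctan(b/H_c)$ as a coordinate instead of $b$, the $\lambda_c$ define one contact structure and are bounded in $C^1$. By Theorem~\ref{thm_Ho}(b) they have contractible closed trajectories whose periods are bounded as $c\to0$.

As in (M2), for small $c$ such a trajectory is either a trajectory of $\lambda$ in $W$, or stays in the region where $\partial_bH_c>0$. In the first case $\ell>0$. In the second $\varphi$ decreases, so $\ell<0$. Both contradict contractibility.
\end{proof}

Lemma~\ref{model} now provides $A$-clusters for every $A\geq2T$.

\begin{propn}\label{standard}
The transverse knot $P$ is standard.
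\end{propn}

\begin{proof}
We use the facts in~\ref{ssec_unknots}. Suppose first that $\xi$ is overtwisted. Take the disk $S$ of Theorem~\ref{thm_Ho}(a) in $W$, take $A>2T+2+\int_S|d\lambda|$, and take $N$ disjoint from $S$. Let $\alpha$ be a non-degenerate perturbation of a modification from Lemma~\ref{model}, with the same $A$-cluster.

The disks in Hofer's family have zero intersection number with $\R\times P$, so they miss it. The plane that bubbles off has positive area, so it is not contained in $\R\times P$, and it misses $\R\times P$ too. By (C3) its asymptotic limit covers some $P_j$. Applying Lemma~\ref{nice} to the underlying somewhere injective plane, we get an embedded plane transverse to the flow and asymptotic to $P_j$. The boundary of a large disk $\Delta$ in it is $C^1$-close to $P_j$, hence transversely isotopic to $P$. It has $sl=-1$, because projection along the flow identifies $\xi|_\Delta$ with $T\Delta$. An area-preserving embedding of $(\Delta,d\alpha)$ into $\C$ lifts to a contact embedding of a flow box about $\Delta$ into $(\R^3,ds+\beta)$. So the flow box is tight, and $\partial\Delta$ and $P$ are standard.

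Now let $\xi$ be tight, and suppose that $P$ is not standard. Then $P$ is a stabilized unknot in a Darboux ball and $sl(P)<-1$. Choose $D$ in that ball, and let $\hat M$ be the double cover branched along $P$ defined by $\ell$ mod $2$. It has an overtwisted connected summand. The lift $\hat P$ is an unknot, so the double cover of $(W,\xi)$ contains an overtwisted disk.

Near $\hat P$ write the covering as $z=w^2/(\sqrt2\,|w|)$. This map preserves $\beta$, so modifications lift to smooth contact forms, and the clusters of Lemma~\ref{model} lift to $A$-clusters. The argument above shows that $\hat P$ is standard, so it has $sl=-1$ with respect to some spanning disk. With respect to a lift of $D$ its self-linking number is $sl(P)<-1$, since the characteristic foliation is unchanged. The difference is the value of $c_1(\hat\xi)$ on a sphere. But $c_1(\hat\xi)$ is the pull-back of $c_1(\xi)$, because $\hat P$ is null-homologous, and $c_1(\xi)$ vanishes on spheres. This is a contradiction.
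\end{proof}

\subsection{Curves through generic points}

\begin{lemma}\label{top}
There are a spanning disk $D$ with $sl(P,D)=-1$, a number $A\geq2T$, and a non-degenerate form $\alpha_+=h\lambda$ with $h>2$ having $P$ as an orbit, such that:
\begin{itemize}
\item[(a)] a class as in {\rm(E2)} is represented by a cycle of action less than $A$;
\item[(b)] all orbits other than $P$ of period at most $A$ have $\ell=0$;
\item[(c)] the covers of $P$ of period at most $A$ have rotation numbers in $(-1,1)$.
\end{itemize}
\end{lemma}

\begin{proof}
On $\R^3$ use coordinates $(s,re^{i\varphi})$. Choose $k(r)\geq0$, supported in $(0,1)$, such that $(1+k)r^2$ has positive derivative for $r>0$ except at one point $r_0$. Choose $0\leq b(s)\leq1$, supported in $(-1,1)$ and equal to $1$ only at $s=0$. Put $F=1+b(s)k(r)$ and $\mu=Fr^2/2$. Off the axis, the Reeb vector field of $F(ds+\beta)$ is a positive multiple of
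\[
\mu_r\partial_s-\mu_s\partial_r-F_r\partial_\varphi .
\]
We have $\mu_r>0$ there, except on the circle $K=\{s=0,\ r=r_0\}$. So $K$ is the only periodic orbit. Since $d\mu_r=0$ along $K$, the linearized flow in the $(s,r)$-plane is unipotent, and $K$ has rotation number zero in the framing of the flat disk that it bounds.

Fix a non-degenerate form $\alpha_0$ defining $\xi$, and $\sigma$ as in (E2). By (E3) there is $A_0$ such that $\sigma$ is represented with action less than $A_0$ for all non-degenerate forms smaller than $2(\max F)\alpha_0$. Choose a point on no periodic orbit of $\alpha_0$, and a chart about it in which $\alpha_0=ds+\beta$. Multiply $\alpha_0$ by $F(s/c^2,r/c)$, with $c$ small. This inserts a rescaled copy of the model.

For small $c$, a trajectory that starts in the inserted piece and leaves the chart cannot return within time $A_0$, since the center of the chart is not periodic. So all orbits other than $K$ of period at most $A_0$ miss the flat disk. Now make a small non-degenerate perturbation keeping $K$. Each orbit of period at most $A_0$ is close to a cover of one of the previous ones. Those close to a cover of $K$ do not wind around it, because its rotation number was zero. Thus (a), (b) and (c) hold for $K$, the flat disk and $A_0$.

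By Proposition~\ref{standard} a contactomorphism takes $K$ to $P$. Transport everything by it, and multiply the form and $A_0$ by a large constant.
\end{proof}

We fix this $D$ and this $A$.

\begin{propn}\label{curves}
Let $\alpha=h\lambda$, with $0<h<2$, be non-degenerate and have an $A$-cluster. For generic $J$ and $x$ in a dense subset of $M$, there is a curve through $(0,x)$ as in Lemma~\ref{nice} which is a plane or a cylinder. It has one positive end, and this end is at an orbit $P_j$ with $\rho_j>0$.
\end{propn}

\begin{proof}
The surface $\R\times P$ is symplectic in the cobordism from $\alpha_+$ to $\alpha$. Choose the almost complex structure so that it is holomorphic. Apply (E3) to the cycle of Lemma~\ref{top}. All ends in the resulting broken curves have period less than $A$.

Consider a curve in the cobordism or in the symplectization of $\alpha$, with ends of period less than $A$. Suppose that each positive end covers $P$ or an orbit with $\ell=0$. We claim that its negative ends are on the cluster. This is clear for covers of $\R\times P$. Otherwise, by~\eqref{wind} and (C3), we have $\ell(c)\leq0$ at all positive ends and $\ell(c)\geq0$ at all negative ends, with strict inequality at a negative end off the cluster. So~\eqref{count} proves the claim.

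Going down level by level, we find a class $\sigma$ as in (E2) represented for $\alpha$ by a cycle made of cluster orbits. These are null-homologous, so $\Gamma=0$ and $c_1(\xi)$ is torsion. Since $U\sigma\neq0$, (E1) gives an embedded curve of index $2$ through $(0,x)$ whose positive ends are on the cluster. By the claim so are its negative ends, and Lemma~\ref{nice} applies.

Let the curve have genus $g_0$, $p\geq1$ positive ends, $q$ negative ends and Euler characteristic $\chi$. Let $c_\tau$ be the first Chern number of $u^*\xi$ relative to the framing of $N$. Projection along the flow identifies the tangent bundle of the curve with $u^*\xi$, and the windings are zero, so $c_\tau=\chi$. On the other hand, we may cap the ends with isotopic copies of $D$, each of relative Chern number $-sl(P,D)=1$. As $c_1(\xi)$ is torsion, this gives $c_\tau=p-q$. Hence
\[
2-2g_0-p-q=p-q,
\]
so $g_0=0$ and $p=1$. By Stokes' theorem and (C2), $q\leq1$. Writing $\mu^\pm\in\{-1,0,1\}$ for the indices of the ends, the Fredholm index is
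\[
2=-\chi+2c_\tau+\mu^+-\sum\mu^-=1-q+\mu^+-\sum\mu^-\leq1+\mu^+ .
\]
Thus $\mu^+=1$, which means $\rho_j>0$.
\end{proof}

\begin{cor}\label{twisting}
$P$ is twisting.
\end{cor}

\begin{proof}
If not, then $\rho=0$ by Lemma~\ref{nonneg}, and Lemma~\ref{model} gives a modification with an $A$-cluster in which all $\rho_j\leq0$. This persists under a small non-degenerate perturbation, since the $P_j$ are hyperbolic or have $\rho_j<0$. In view of (M1), we contradict Proposition~\ref{curves}.
\end{proof}

\subsection{Passing to the limit}

A \emph{transverse plane} is a proper immersion $\C\to W$, positively transverse to the flow, which takes large circles to loops that are homologous to a longitude in a punctured neighborhood of $P$.

\begin{propn}\label{planes}
Let $\alpha$ be a small modification from Lemma~\ref{model}, or let $\rho=0$ and $\alpha=\lambda$. Then every $x\in W$ lies on a transverse plane for $\alpha$.
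\end{propn}

\begin{proof}
In both cases every orbit of $\alpha$ in $W$ of period at most $A$ has $\ell>0$. Let $T'$ be the period of $P$ for $\alpha$, and let $\alpha_n\to\alpha$ be non-degenerate forms keeping $P$.

For large $n$, $\alpha_n$ has an $A$-cluster whose periods tend to $T'$. For a modification it is $\{P\}$. For $\alpha=\lambda$, take $P$ and all orbits of period at most $A$ with $\ell\leq0$. These converge to covers of $P$. If one of them comes from a point of period $k$ of the local return map, its successive increments satisfy $w_{j+1}=(Df(0)+o(1))w_j$ and $w_0+\dots+w_{k-1}=0$. As $Df(0)$ is unipotent, $w_0=0$ (this is the argument of~\cite{SS}). So the orbits are graphs. Their differences approximately follow the linearized flow along $P$, which has rotation number zero. This gives (C1), and (C2) follows by continuity.

Proposition~\ref{curves} gives curves $\util_n$ through $(0,x_n)$, where $x_n\to x$ and $J_n\to J$. They miss $\R\times P$, and $\ell$ vanishes on all loops in them. We shall use the following observation.

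\smallskip
$(*)$ \emph{Suppose the domains contain half-cylinders $[-L_n,\infty)\times\R/\Z$ about the positive puncture, with $L_n\to\infty$, whose areas tend to $0$. Then the loops $u_n(0,\cdot)$ converge to $P$, up to shifts of the parameter.}
\smallskip

Indeed, there is too little area for bubbling. After translation in $\R$, any subsequence has a further subsequence converging to a finite-energy cylinder with area zero and action $T'$. This is a trivial cylinder over a $T'$-periodic trajectory~\cite{props2}. If the trajectory lay in $W$ it would have $\ell=0$. So it is $P$.

If infinitely many $\util_n$ were cylinders, their areas would tend to $0$, and $(*)$ would give $x\in P$. So we may assume that they are planes. Reparametrize them so that the norm of the gradient has maximum $1$, attained at $0$. After translation, a subsequence converges to a nonconstant plane $\vtil=(b,v)$ of energy at most $T'$. By positivity of intersections it misses $\R\times P$. By~\cite{Ho} some large circles converge to a closed trajectory whose period is the area of $\vtil$. As before, this is $P$, and the area is $T'$.

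No area is lost, so $(*)$ applies to the circles $|\zeta|=|\zeta_n|$ for every sequence $\zeta_n\to\infty$. It follows that the points mapped to $x_n$ stay bounded, whence $x\in v(\C)$. It also follows that large circles are mapped by $v$ to loops converging to $P$. These have $\ell=0$, so they are longitudes, and $v$ is proper in $W$. Finally, the $\xi$-component of $dv$ does not vanish identically. Its zeros would have positive order and would persist for $u_n$. So it has none, and $v$ is a transverse plane.
\end{proof}

\section{Building the open books}\label{sec_sections}

\subsection{Averaging transverse planes}

\begin{propn}\label{average}
Let $P$ be unknotted and twisting, and suppose that every point of $W$ lies on a transverse plane. Then $P$ binds an adapted open book whose pages agree near $P$ with the level sets of the function $\theta$ of Lemma~\ref{angle}.
\end{propn}

\begin{proof}
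Let $X$ be a positive multiple of $R$ on $W$ with $d\theta(X)=1$ near $P$. By Lemma~\ref{angle} it is complete. So its flow $\psi_s$ extends continuously to the one-point compactification $W^+$, fixing the new point.

A transverse plane $v$ has a dual class in $H^1(W;\Z)$, represented by a closed form $\omega_v$ which equals $d\theta$ near $P$. Let $\mu$ be an ergodic invariant probability measure on $W$. Close up long recurrent segments of a $\mu$-typical trajectory by short arcs. The integral of $\omega_v$ over such a loop is the number of crossings with $v$, up to a bounded error. By the ergodic theorem $\int\omega_v(X)\,d\mu\geq0$, and the inequality is strict if $v$ meets the support of $\mu$.

This integral depends linearly on the class of $\omega_v$. Choose planes $v_1,\dots,v_k$ whose classes span the same real vector space as the classes of all transverse planes, and put $\omega=\sum\omega_{v_i}$. Some plane meets the support of $\mu$, so some $\omega_{v_i}$ has nonzero integral. Hence $\int\omega(X)\,d\mu>0$.

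The function $\omega(X)$ equals $k$ near $P$. Thus it is continuous on $W^+$ and has positive integral for every invariant probability measure there. By compactness, its time average over $[0,L]$ is everywhere positive for some $L$. The closed form
\[
\bar\omega=\frac1L\int_0^L\psi_s^*\omega\,ds
\]
is cohomologous to $\omega$, equals $k\,d\theta$ near $P$, and satisfies $\inf\bar\omega(X)>0$.

Dividing $\bar\omega$ by the positive generator of its group of periods and integrating, we get a fibration $W\to\R/\Z$ with connected fibers. Every trajectory crosses every fiber infinitely often in both directions. A fiber is the interior of a compact surface whose boundary curves are longitudes, and its fundamental group injects into that of $W$. Longitudes are contractible in $W$, so the fiber is an open disk. Therefore the fibration is $\theta+\mathrm{const}$ near $P$, and the closures of the fibers are closed disks.
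\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{ssec_main}

Assume (iii). By Corollary~\ref{twisting}, $P$ is twisting. Apply Propositions~\ref{planes} and~\ref{average} to a modification $\lambda'$. Its rotation number along $P$ is positive, so we obtain a smooth open book with disk pages which supports $\ker\lambda'$. Hence $(M,\xi)$ is the tight $3$-sphere~\cite{Gir}, and $sl(P)=-1$ by Proposition~\ref{standard}.

Every point of $W$ lies on a transverse plane for $\lambda$ itself. For $\rho=0$ this is Proposition~\ref{planes}. For $\rho>0$, Theorem~\ref{thm_HS} now applies, and its pages are such planes. Proposition~\ref{average} gives (ii), which clearly implies (i).

Assume (i), with section $\Sigma$. Then $W$ is the mapping torus of a diffeomorphism of an open disk. So the exterior of $P$ is irreducible with fundamental group $\Z$, hence a solid torus. Thus $P$ generates $H_1(M)$. As $P$ is null-homologous, $M=S^3$ and $P$ is unknotted. The class dual to $\Sigma$, co-oriented by the flow, is $\pm\ell$ and is positive on all periodic orbits in $W$.

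To find the sign, represent $\ell$ by a closed form $\omega$ equal to $d\arg z/2\pi$ near $P$. Then $\omega(R)$ is bounded, and Stokes' theorem gives
\[
\int_W\omega(R)\,\lambda\wedge d\lambda=\int_W\omega\wedge d\lambda=T>0 .
\]
If the dual class were $-\ell$, the time averages of $\omega(R)$ would be nonpositive almost everywhere. So it is $\ell$, and (iii) holds. \qed

\subsection{Proof of Theorem~\ref{main_index}}

Necessity follows from Theorem~\ref{main}, and sufficiency for $\rho>0$ is Theorem~\ref{thm_HS}. Let $\rho=0$.

We use the quantitative form of Theorem~\ref{thm_HS} given in~\cite[Theorem~1.7]{HS2}. For a form $\alpha$, it requires linking only with those orbits of index at most $2$ whose period is at most $1+\int_{D_0}|d\alpha|$. Here $D_0$ is any \emph{special robust} spanning disk, which means two things. First, its characteristic foliation has a single singular point, which is positive and in Hofer's elliptic normal form. Second, a fixed collar of the boundary is transverse, off $P$, to the Reeb vector fields of all $C^\infty$-close forms $h\alpha$ with $h=1$ and $dh=0$ along $P$.

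Since $sl(P)=-1$, there is a spanning disk $D_0$ with the first property for $\lambda$ which equals $\{\arg z=0\}$ near $P$; see~\cite[Sections~3.1 and~3.2]{Hr}. Here we fix coordinates as in Lemma~\ref{normal} with $\epsilon\leq1/100$. Put $A=2T+2+\int_{D_0}|d\lambda|$.

When $g$ has a local maximum, Lemma~\ref{model} holds for this fixed $\epsilon$ and every $A$. Indeed, the bound $\epsilon\leq T/(100A)$ served in that case only to control closed solutions near $0$ after the first cut-off. Such solutions cross the gradient lines of $g$ counterclockwise, so they have $\ell>0$.

Let $\lambda'$ be a small modification so obtained. The diffeomorphism in (M1) preserves $D_0$, so the first property holds for $\lambda'$. Near $P$ we have $d\lambda'|_{D_0}=-2ax\,dx\wedge dt$, which vanishes exactly to first order, and this gives the second. Also $1+\int_{D_0}|d\lambda'|<A$. By Lemma~\ref{model}(a) and our hypothesis, all orbits of $\lambda'$ of index at most $2$ and period at most $A$ are linked with $P$. So $P$ bounds a disk-like global surface of section for $\lambda'$.

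Any given orbit of $\lambda$ in $W$ is an orbit of $\lambda'$ when the modification is small enough, and therefore links $P$ positively. Theorem~\ref{main} finishes the proof. \qed

\subsection{Proof of Theorem~\ref{main_reg}}

In~\ref{ssec_main} the open book came from Proposition~\ref{average}. Outside the exceptional case, the page containing the smooth strip of Lemma~\ref{angle} is a smooth section. It remains to give the example.

Choose disjoint round annuli in $\{|z|<\frac12\}$ shrinking to $0$. In the $n$-th one choose a smooth Jordan curve $c_n$ around $0$, oriented counterclockwise, with an arc along which $\arg z$ decreases by $n$. Let $\Theta$ be a homeomorphism of $\C$ which is the identity off these annuli, is a diffeomorphism off $0$, and takes each $c_n$ to a circle centered at $0$. Put
\[
G(z)=\Phi_0(|z|)+\sum_{n\geq1}\epsilon_n\Phi_n(|\Theta(z)|).
\]
For $n\geq1$, the function $\Phi_n$ is smooth and bounded, vanishes on $[0,1/n]$ and has positive derivative beyond. The function $\Phi_0$ vanishes on $[0,1]$ and increases to infinity. If the $\epsilon_n>0$ are small enough, then $G$ is smooth, it is flat at $0$, it has no other critical point, and $1-G+\frac12z\cdot\nabla G>0$ on $\{G\leq1\}$.

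The hypersurface $\{\pi|w|^2+G(z)=1\}\subset\C^2$ is then star-shaped. Its standard contact form is $(1-G)\,dt+\beta$, where $t=\arg w/2\pi$. The orbit $P=\{z=0\}$ is unknotted. On every other trajectory $z$ runs counterclockwise along a level curve of $G$, so (iii) holds.

Suppose that $P$ bounds a $C^1$-embedded disk-like global surface of section $\Sigma$. Then $z/|z|$ extends continuously from $\Sigma\setminus P$ to $\Sigma$, so $\arg z$ has a lift on $\Sigma\setminus P$ bounded by some $C$. In the infinite cyclic cover of $W$, the lifts of $\Sigma\setminus P$ lie in the slabs $|\arg z-2\pi k|\leq C$. Each separates the two sides of its slab, and trajectories cross it only towards the side where $\arg z$ is large. Hence $\arg z$ cannot drop by more than $2C+2\pi$ along any trajectory. The trajectories over $c_n$ violate this for large $n$. \qed

\appendix

\section{Trajectories converging to a degenerate maximum}

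We keep the notation $G=-g\geq0$, $V$ and $\theta$ from the proof of Lemma~\ref{angle}.

\begin{propn}\label{spiral}
If a nonzero solution $z(t)$ of~\eqref{ode} tends to $0$ as $t\to+\infty$ or as $t\to-\infty$, then the variation of $\theta(z(t))$ in that direction is infinite.
\end{propn}

\begin{proof}
The two cases are symmetric, so let $t\to+\infty$ and suppose that the variation is finite. After an integer shift of time it is less than $1$ on $[0,\infty)$. Then for $t\geq0$ the solution meets each integral curve of $V$ at most once. We show that $G(z(t))$ cannot tend to zero. Below, $C$ denotes constants that depend only on $G$.

\smallskip
\noindent\emph{Step 1: the change of $G$ is cubic.} By~\eqref{genfun}, the gradient of $G$ at the midpoint of $z(n)$ and $z(n+1)$ is orthogonal to their difference. Taylor's formula, \eqref{cone} and H\"older's inequality give
\begin{equation}\label{drift}
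|G(z(n+1))-G(z(n))|\leq C|z(n+1)-z(n)|^3\leq C\int_n^{n+1}|\nabla G(z(t))|^3\,dt .
\end{equation}

\noindent\emph{Step 2: a slowly varying scale.} For $z\neq0$ near $0$ put
\[
\eta=\|D^2G\|+|\nabla G|^{1/2},\qquad r=\kappa\,|\nabla G|/\eta ,
\]
in the manner of~\cite{FP}. Note that $r\leq\kappa|\nabla G|^{1/2}\leq\kappa\eta$. Since $D^3G$ is bounded, we can fix $\kappa>0$ so small that, on the disk of radius $10r(z)$ about $z$, the vector $\nabla G$ and the numbers $\eta$ and $r$ differ from their values at $z$ by at most one percent.

Since $G\geq0$ on this disk, moving from $z$ a distance $2r(z)$ in the direction $-\nabla G(z)$ shows that $G\geq\frac32r|\nabla G|$ at $z$. So $G\leq2G(z)$ on the disk of radius $r(z)$, and $|\nabla G|^2\leq CG$. The last inequality gives $G(z(t))\leq CG(z(n))$ for $t\in[n,n+1]$.

\smallskip
\noindent\emph{Step 3: from time to area.} There are arbitrarily large $n_0$ such that $c=G(z(n_0))\geq G(z(n))$ for all $n\geq n_0$. For $t\geq n_0$, the disk $B_t$ of radius $r(z(t))$ about $z(t)$ lies in
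\[
E=\{w:\ |w|\leq\delta,\ G(w)\leq Cc\},
\]
where $\delta\to0$ as $n_0\to\infty$.

Let $w\in B_t$. On the concentric disk ten times as large, $\dot z$ and $V$ are almost constant and almost orthogonal. So the solution meets the integral curve of $V$ through $w$ within time $5r(w)/|\nabla G(w)|$ of $t$, without leaving that disk. For large $n_0$ the disk does not contain $z(0)$, so the meeting time is positive. There is at most one such time. Therefore $\{t\geq n_0: w\in B_t\}$ has measure at most $10r(w)/|\nabla G(w)|$. Summing~\eqref{drift} and using Fubini's theorem, we get
\begin{equation}\label{lower}
c\leq C\int_{n_0}^\infty\!\int_{B_t}\frac{|\nabla G|^3}{r^2}\,dw\,dt\leq C\int_E\frac{|\nabla G|^2}{r}\,dw\leq C\int_E|\nabla G|\,\eta\,dw .
\end{equation}

\noindent\emph{Step 4: integration along lines.} Let $k$ be the restriction of $G$ to a chord of the disk $|w|\leq\delta$, parametrized by length, and let $u$ be a regular value of $k$. If $x_1<x_2<x_3$ are consecutive solutions of $k=u$, then $k'$ and $k''$ have zeros in $[x_1,x_3]$ by Rolle's theorem. Hence
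\[
|k''(x_1)|+|k'(x_1)|^{1/2}\leq C(x_3-x_1).
\]
The last two solutions contribute a bounded amount, so $\sum_{k(x)=u}(|k''(x)|+|k'(x)|^{1/2})\leq C$. Integrating over $0\leq u\leq Cc$ gives
\begin{equation}\label{line}
\int_{\{k\leq Cc\}}|k'|\big(|k''|+|k'|^{1/2}\big)\,dx\leq Cc .
\end{equation}
The product of a nonzero linear form and a nonzero quadratic form does not vanish identically. By homogeneity and compactness,
\[
|\nabla G|\,\eta\leq C\int_{|e|=1}|\partial_eG|\big(|\partial_e^2G|+|\partial_eG|^{1/2}\big)\,de
\]
at every point. Integrate~\eqref{line} over the chords with direction $e$, which fill a band of width $2\delta$, and then over $e$. This yields $\int_E|\nabla G|\,\eta\,dw\leq C\delta c$. Together with~\eqref{lower} we obtain $c\leq C\delta c$, which is false for small $\delta$.
\end{proof}

\end{document}
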